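# The sharp Sobolev threshold for the geometrically nonlinear two-well problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Della Porta and Rüland constructed solutions of the planar two-well problem with $\nabla u\in W^{s,p}$ for $sp<\theta_0$, where $\theta_0>0$ is a small unspecified constant. We reach the optimal value $\theta_0=1$. One piecewise affine solution works for all $sp<1$, and its singular set has box dimension one. The result holds for every compact frame-indifferent subset of $SL_2$, on Lipschitz domains, and for $C^1$ data. It implies that the singularly perturbed energy scales like $\varepsilon^{1-o(1)}$ for affine data in the interior of the hull.

## 1. Introduction

Let $SL_2$ be the set of real $2\times2$ matrices of determinant one. A *well* is a set $SO(2)A$ with $A\in SL_2$. Put
$$S(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad L(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad K_\delta=SO(2)S(\delta)\cup SO(2)S(-\delta),\quad\delta>0 .$$
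For compact $K\subset SL_2$, let $\operatorname{int}K^{qc}$ be the interior of the quasiconvex hull relative to $SL_2$. Stress-free martensitic microstructures are modelled by
$$\nabla u\in K\ \text{ a.e. in }\Omega,\qquad u=Mx\ \text{ on }\partial\Omega. \tag{1}$$

### Known results

Let $K=K_\delta$ and $M\in\operatorname{int}K_\delta^{qc}$.

* Müller and Šverák [MS] proved that (1) has Lipschitz solutions.
* Dolzmann and Müller [DM] proved that a map with $\nabla u\in K_\delta$ and $\nabla u\in BV$ is locally a simple laminate, with straight interfaces that extend to the boundary. Such a map cannot have these boundary values.
* Della Porta and Rüland [DPR, Theorem 1], building on Rüland, Zillinger and Zwicknagl [RZZ1, RZZ2], found solutions on polygonal domains with $\nabla u\in W^{s,p}$ for $sp<\theta_0$. Their $\theta_0\in(0,1)$ balances a slow $L^1$ decay rate against a large $BV$ growth rate.

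To my knowledge, [DPR] is the best previous regularity result. Solutions with finitely many affine pieces are known for other, specially symmetric wells and special data [CKZ].

Lower bounds for singularly perturbed energies limit the regularity of solutions [RTZ]. For $M=\mathrm{Id}$, which lies on the boundary of $K_\delta^{qc}$, Chan and Conti [CC] proved the energy scaling $\varepsilon^{2/3}$. On this basis it is suggested in [DPR, §1.2] that the scaling and the regularity threshold for interior data are probably no better. We show that both are better.

### New results

**Theorem 1.** Let $K\subset SL_2$ be compact with $SO(2)K=K$. Let $\Omega\subset\mathbb R^2$ be bounded and open, with
$$|\{x\in\mathbb R^2:\operatorname{dist}(x,\partial\Omega)<r\}|\le C_\Omega r\qquad(0<r<1).\tag{2}$$
Let $u_0\in C^1(\mathbb R^2;\mathbb R^2)$ satisfy $\nabla u_0\in\operatorname{int}K^{qc}$ on $\overline\Omega$, and let $\varrho>0$. Then there are a Lipschitz map $u:\overline\Omega\to\mathbb R^2$, a compact set $\Sigma$ with $\partial\Omega\subset\Sigma\subset\overline\Omega$, and a constant $C$ such that:

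1. $u=u_0$ on $\partial\Omega$, and $|u-u_0|\le\varrho$ in $\Omega$.
2. In $\Omega\setminus\Sigma$ the map $u$ is locally affine and $\nabla u\in K$.
3. For $0<r<1/3$,
$$|\{x:\operatorname{dist}(x,\Sigma)<r\}|\le r\exp\big(C(\log\tfrac1r)^{5/6}\big).\tag{3}$$
4. $\nabla u\in W^{s,p}(\Omega)$ for **all** $s\in(0,1)$ and $p\in[1,\infty)$ with $sp<1$. The same holds for every bounded function of $\nabla u$, in particular for the phase indicators.

Lipschitz domains and finite unions of triangles satisfy (2). The next theorem shows that the range $sp<1$ is optimal and determines the exponent of the energy
$$E(\varepsilon)=\inf\Big\{\int_\Omega\operatorname{dist}^2(\nabla v,K)\,dx+\varepsilon|D^2v|(\Omega):\ v\in W^{1,2},\ \nabla v\in BV,\ v=Mx\text{ on }\partial\Omega\Big\}.$$

**Theorem 2.** Let $K$ be a finite union of wells, $\Omega$ a bounded connected Lipschitz domain, and $M\in(\operatorname{int}K^{qc})\setminus K$.

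(a) No solution of (1) has $\nabla u\in W^{s,p}(\Omega)$ with $s\in(0,1)$ and $sp\ge1$.

(b) There are $c,C>0$ such that $c\,\varepsilon\le E(\varepsilon)\le\varepsilon\exp\big(C(\log\frac1\varepsilon)^{5/6}\big)$ for $0<\varepsilon<1/3$.

Part (a) and the lower bound in (b) are elementary. The new content is Theorem 1 and the upper bound in (b).

For $K_\delta$ and affine data, the exponential factor in (3) cannot be replaced by a constant. That would give $\nabla u\in BV$, contradicting [DM]. I do not claim that the power $5/6$ is optimal.

### Method

The scheme of [DPR] approaches the wells in infinitely many steps and loses a fixed factor at each step. We reach the wells exactly in one step, except near finitely many segments. The remaining set has arbitrarily small content in every dimension greater than one, and we iterate only there.

Second-order laminates supported on the wells go back to Ball and James [BJ]. As remarked in [DPR, §1.1], using them in this way requires a determinant-preserving replacement that attains the wells exactly. The difficulty is that the inner laminate lies in the boundary of the hull, so the usual cut-off leaves the hull.

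We describe area-preserving maps by generating functions, a classical tool of symplectic geometry. The key point, Lemma 7, is that for a suitable type of generating function, one rank-one translation of the Hessian pushes the whole laminate into the interior of the hull.

## 2. Patterns and their cost

For a bounded open set $V\subset\mathbb R^2$ and $0<\sigma<1$ define the *cost*
$$I_\sigma(V)=\int_V\operatorname{dist}(x,\mathbb R^2\setminus V)^{\sigma-1}\,dx .$$
**No construction and no constant $c$ or $C$ below depends on $\sigma$.** All cost estimates hold for all $\sigma\in(0,1)$ simultaneously.

Recall the Whitney decomposition [St, Ch. VI]. It is a locally finite cover of $V$ by closed dyadic squares $Q$ with disjoint interiors and $\operatorname{diam}Q\le\operatorname{dist}(Q,\mathbb R^2\setminus V)\le4\operatorname{diam}Q$. Touching squares have side ratio at most $4$. We use three elementary facts.

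* **(I1)** $I_\sigma$ is countably additive on disjoint open sets, and $I_\sigma(x+rV)=r^{1+\sigma}I_\sigma(V)$. If $f$ is a $\Lambda$-bi-Lipschitz homeomorphism of the plane, then $I_\sigma(f(V))\le\Lambda^3I_\sigma(V)$.
* **(I2)** If $V$ is convex with diameter at most $r$, then $I_\sigma(V)\le\pi r^{1+\sigma}/\sigma$. Indeed, the level curves of the distance have length at most $\pi r$.
* **(I3)** The sides $r_i$ of the Whitney squares of $V$ satisfy $\sum r_i^{1+\sigma}\le8I_\sigma(V)$. Indeed, the distance is at most $8r_i$ on the $i$-th square.

A **pattern on $V$ with datum $M\in SL_2$** is a pair $(u,O)$ with the following properties. The map $u:\mathbb R^2\to\mathbb R^2$ is Lipschitz and equals $Mx$ outside $V$. The set $O\subset V$ is open and has full measure in $V$. On each component of $O$, called a *cell*, $u$ is affine with gradient in $SL_2$.

**Refinement.** Suppose some cells $V_j$, with gradients $F_j$, carry uniformly Lipschitz patterns $(u_j,O_j)$ with data $F_j$. Then $u+\sum_j(u_j-F_jx)$ defines a pattern in which each $V_j$ is replaced by $O_j$. Costs add by (I1).

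**Transplantation.** Suppose a pattern is given on a parallelogram $V_0=x_0+T(0,1)^2$, where the linear map $T$ is $\Lambda$-bi-Lipschitz. Let $V$ be any bounded open set. The images under $T$ of the Whitney squares of $T^{-1}V$ fill $V$, up to a null set, with translated and dilated copies of $V_0$. Rescaling the pattern to each copy gives a pattern on $V$ with the same datum and the same gradients. If $W$ is a union of original cells and $W'$ is the union of its copies, then (I1) and (I3) give
$$I_\sigma(W')\le8\Lambda^3I_\sigma(W)\,I_\sigma(V).\tag{4}$$

## 3. Three tools

Write $\tau^\perp=(-\tau_2,\tau_1)$, $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ and $E_i=e_i\otimes e_i$.

### Generating functions

Fix a matrix $P$ with $\operatorname{tr}P=-1$. For symmetric $H$ put
$$X(H)=\mathrm{Id}+PJH,\qquad \mathcal G(H)=\big(X(H)+JH\big)X(H)^{-1},$$
the latter being defined where $\det X(H)>0$.

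**Lemma 3.** (i) We have $\det\mathcal G(H)=1$. For $n\in\mathbb R^2$ and $\tau=X(H)Jn$,
$$D\mathcal G(H)[n\otimes n]=(\det X(H))^{-2}\,\mathcal G(H)\,\tau\otimes\tau^\perp .$$

(ii) Let $\psi\in C^{1,1}(\mathbb R^2)$ equal $\frac12q\cdot H_0q$ outside an open parallelogram $\Pi$. Suppose $\det X(D^2\psi)\ge c>0$ a.e. Then $\Phi=\mathrm{id}+PJ\nabla\psi$ is a bi-Lipschitz homeomorphism of the plane, with constant controlled by $c$, $|P|$ and $\|D^2\psi\|_\infty$. The map $v=(\Phi+J\nabla\psi)\circ\Phi^{-1}$ satisfies
$$(\nabla v)\circ\Phi=\mathcal G(D^2\psi)\ \text{ a.e.},\qquad v(x)=\mathcal G(H_0)x\ \text{ outside }\Phi(\Pi)=X(H_0)\Pi .$$

*Proof.* (i) Put $Z=JH$, which is traceless, and $Y=X+Z=\mathrm{Id}+(P+\mathrm{Id})Z$. We have $\det(\mathrm{Id}+AZ)=1+\operatorname{tr}(AZ)+\det A\det Z$ and $\det(P+\mathrm{Id})=\det P$. Hence $\det Y=\det X$.

The adjugate $\operatorname{adj}A=(\operatorname{tr}A)\mathrm{Id}-A$ is linear and reverses products, so $\operatorname{adj}Y=\mathrm{Id}+ZP$. Differentiating $\mathcal G=\mathrm{Id}+ZX^{-1}$ gives
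$$\dot{\mathcal G}=(\mathrm{Id}-ZX^{-1}P)\dot ZX^{-1}=(\mathrm{Id}+ZP)^{-1}\dot ZX^{-1}=\frac{\mathcal G\,X\dot ZX^{-1}}{\det X}.$$
Here $\dot Z=\xi\otimes\xi^\perp$ with $\xi=Jn$. It remains to use
$$A(\xi\otimes\xi^\perp)A^{-1}=(\det A)^{-1}A\xi\otimes(A\xi)^\perp .\tag{5}$$

(ii) The map $\Phi$ is Lipschitz with Jacobian at least $c$, hence quasiregular. By Stoilow factorization [AIM, §5.5], it is a quasiconformal homeomorphism of the plane followed by an entire function. Outside $\Pi$, $\Phi$ is an invertible linear map, so the entire function is affine. Thus $\Phi$ is a quasiconformal homeomorphism. Its inverse lies in $W^{1,2}_{\rm loc}$ and has bounded gradient, so it is Lipschitz. The rest is the chain rule. ∎

### Making a function piecewise quadratic

**Lemma 4.** Let $V$ be bounded and open. Let $\psi\in C^{1,1}_{\rm loc}(V)$ satisfy $|D^2\psi-H|\le\kappa$ a.e. for a constant symmetric $H$. Then there are $\varphi\in C^{1,1}(\mathbb R^2)$ and an open set $V'\subset V$ of full measure such that:

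* $\varphi$ and $\nabla\varphi$ vanish outside $V$, and $|D^2\varphi|\le C\kappa$;
* $\psi+\varphi$ is a quadratic polynomial on each component of $V'$;
* $I_\sigma(V')\le C\sigma^{-1}I_\sigma(V)$.

The constant $C$ is absolute.

*Proof.* Join the centre of each Whitney square to all corners of Whitney squares on its boundary. This gives a locally finite conforming triangulation of $V$. It has at most 16 triangles per square, and finitely many shapes up to similarity.

We use the Powell–Sabin element [PS]. Split a triangle into twelve by its medians and the segments joining its edge midpoints. There is a unique $C^1$ piecewise quadratic function with prescribed values and gradients at the vertices and prescribed normal derivatives at the edge midpoints. Interpolants with common data join in a $C^1$ way across a common edge.

Let $\psi+\varphi$ be this interpolant of $\psi$. On a triangle of diameter $r$, let $\psi_0$ be the quadratic with Hessian $H$ that agrees with $\psi$ to first order at a vertex. Then $|D^k(\psi-\psi_0)|\le C\kappa r^{2-k}$ for $k=0,1,2$. Interpolation is linear and reproduces $\psi_0$, so scaling gives $|D^k\varphi|\le C\kappa r^{2-k}$.

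On the triangle we have $r\le\operatorname{dist}(\cdot,\mathbb R^2\setminus V)$. Hence the extension of $\varphi$ by zero is $C^{1,1}$ and has the stated properties. Let $V'$ be the union of the open subtriangles, and apply (I1)–(I3). ∎

### Approximate lamination

The following is Conti's rhombus construction [Co] (see also [DPR, Lemma 4.1]), written with a generating function.

**Lemma 5.** For each $\Lambda\ge1$ there is $C\ge2$ with the following property. Let $M\in SL_2$, $|\tau|=1$ and $t_-<0<t_+$, with $|M|,|t_\pm|\le\Lambda$. Let $0<h\le1/C$. Then every bounded open $V$ carries a pattern $(u,O)$ with datum $M$ such that each gradient is within $Ch$ of one of the two matrices $M(\mathrm{Id}+t_\pm\tau\otimes\tau^\perp)$, and
$$I_\sigma(O)\le Ch^{-5}\sigma^{-1}I_\sigma(V).$$

*Proof.* After rotating coordinates and multiplying on the left, we may assume $M=\mathrm{Id}$ and $\tau=e_1$. Put $\lambda=t_+/(t_+-t_-)$ and $m=h(1-\lambda)$. Cut the triangle $\{x,y\ge0,\ x+y\le1\}$ along the segments from $(m,\lambda)$ to $(m,0)$, $(1,0)$, $(0,1)$ and $(0,\lambda)$. Define
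$$f(x,y)=\begin{cases}1-\frac{x^2}m-\frac{y^2}\lambda&\text{on the rectangle},\\[2pt]
\frac{(1-x)^2}{1-m}-\frac{y^2}\lambda&\text{on the triangle along the $x$-axis},\\[2pt]
\frac{(1-y)^2}{1-\lambda}-\frac{x^2}m&\text{on the triangle along the $y$-axis},\\[2pt]
\frac{(1-x-y)^2}{1-m-\lambda}&\text{on the remaining triangle},\end{cases}$$
and $f=0$ for $x+y\ge1$. The identity
$$\frac{A^2}a+\frac{B^2}b-\frac{(A+B)^2}{a+b}=\frac{ab}{a+b}\Big(\frac Aa-\frac Bb\Big)^2$$
shows that adjacent formulas differ by a multiple of the square of an affine function vanishing on their common edge. The formulas along each axis are even across it. Therefore
$$\psi(q)=\tfrac12(1-\lambda)t_+\,f(h|q_1|,|q_2|)$$
is $C^{1,1}$. It is quadratic on each of 16 convex pieces of the rhombus $\{h|q_1|+|q_2|<1\}$, and zero outside. On the rhombus,
$$\partial_{22}\psi\in\{t_-,\ t_+,\ t_+/(1-h)\},\qquad|\partial_{11}\psi|+|\partial_{12}\psi|\le Ch .$$
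Apply Lemma 3 with $P=-\frac12\mathrm{Id}$, for which $\det X(tE_2)=1$ and $\mathcal G(tE_2)=S(t)$. This gives a pattern on the rhombus with the required gradients. Its cost is at most $Ch^{-2}/\sigma$, by (I1) and (I2). Transplantation contributes a factor $Ch^{-3}I_\sigma(V)$. ∎

## 4. The two-well construction

In this section $c,C>0$ depend only on $\delta$, unless stated otherwise. For $F\in SL_2$ put $c_{ij}=Fe_i\cdot Fe_j$ and
$$d_1(F)=1-c_{11},\qquad d_2(F)=1+\delta^2-c_{22},\qquad d=\min(d_1,d_2).$$
Since $c_{12}^2=c_{11}c_{22}-1$, we have $K_\delta=\{d_1=d_2=0\}$, and the two wells correspond to $c_{12}=\pm\delta$. Let $U=\{F\in SL_2:d(F)>0\}$. This is a bounded set.

The functions $d_i$ are invariant under $F\mapsto RF$ for $R\in SO(2)$, and under $F\mapsto\Theta F\Theta$, where $\Theta=\operatorname{diag}(1,-1)$. The second symmetry changes the sign of $c_{12}$. It acts on maps by $u\mapsto\Theta u(\Theta\,\cdot)$.

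### 4.1 A family of rank-one segments

Set
$$\Gamma=\delta+\frac1\delta,\qquad\mu=2+\frac1{\delta^2},\qquad\beta_0=\frac{\min(1,\delta)}{4\mu}.$$
For $\beta\in[\beta_0/2,2\beta_0]$ put
$$a=\delta-\beta,\qquad t_*=\frac{2a}{1+a^2}\le1,\qquad F_\beta(t)=S(a)L(-t)S(-\beta).$$
These choices ensure
$$4\beta<2\mu\beta\le\delta,\qquad2\mu a\ge\mu\delta>\Gamma.\tag{6}$$

For any $F$ let $f_F(b)=|F(be_1+e_2)|^2-1-(\delta-b)^2$. The matrix $F=F_\beta(t)$ has $Fe_1=(1-at,-t)$ and $F(\beta e_1+e_2)=(a,1)$. From this one computes
$$\begin{aligned}d_1(F)&=(1+a^2)(t_*-t)\,t,\\ f_F(b)&=(1+a^2)(t_*-t)(b-\beta)\big(2-t(b-\beta)\big),\\ d_2(F)=-f_F(0)&=(1+a^2)(t_*-t)\,\beta(2+\beta t),\\ c_{12}&=a-(1+a^2)t-\beta c_{11}.\end{aligned}\tag{7}$$
Thus $F_\beta(t)\in U$ for $0<t<t_*$, and $F_\beta(t_*)\in SO(2)S(-\delta)$. Define
$$\mathcal S=\{RF_\beta(t):\ R\in SO(2),\ \beta_0/2\le\beta\le2\beta_0,\ 0<t<t_*\}.$$

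**Lemma 6.** Let $0<\eta\le1$ and $d(M)\ge\eta$. Every bounded open $V$ carries a pattern $(u,O)$ with datum $M$ whose gradients lie in $(\mathcal S\cup\Theta\mathcal S\Theta)\cap\{d\ge c\eta\}$, and
$$I_\sigma(O)\le C\eta^{-20}\sigma^{-2}I_\sigma(V).$$

*Proof.* First, if $F\in U$ and $f_F(b)=0$ for some $b\in[\beta_0/2,2\beta_0]$, then $F\in\mathcal S$. Indeed, for a suitable rotation $R$ the matrix $S(b-\delta)R^{-1}FS(b)$ fixes $e_2$. It therefore equals $L(-t)$ for some $t$, and $d_1(F)>0$ forces $0<t<t_*$.

Let $M_*=F_{\beta_0}(t_*-c_1\eta)$ with a small constant $c_1$. By (7),
$$c\eta\le d_i(M_*)\le\eta/2,\qquad f_{M_*}(\beta_0/2)\le-c\eta,\qquad f_{M_*}(2\beta_0)\ge c\eta .$$
Both $d_i(F)$ and $f_F(b)$ are affine in $F^TF$. By the intermediate value theorem, there is thus $c_2>0$ such that
$$F\in SL_2,\quad|F^TF-M_*^TM_*|\le c_2\eta\quad\Longrightarrow\quad F\in\mathcal S,\quad d(F)\ge c\eta.\tag{8}$$

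Along the line $ML(-t)$, the function $d_2$ is constant and $d_1$ is a strictly concave quadratic. So $d_1$ takes the value $d_1(M_*)$ at two parameters $t_-<0<t_+$. These are bounded, because $U$ is bounded. Apply Lemma 5 with $\tau=e_2$ and $h=c_3\eta^2$, where $c_3$ is small. The resulting gradients $F$ satisfy $|d_1(F)-d_1(M_*)|\le Ch$ and $d_2(F)>\eta/2$.

Refine each cell in the same way along the line $FS(t)$, on which $d_1$ is constant. The new gradients $F$ satisfy $|d_i(F)-d_i(M_*)|\le Ch$ for $i=1,2$. Hence $|c_{12}(F)|$ and $|c_{12}(M_*)|$ differ by at most $C\sqrt h$. For small $c_3$, (8) applies to $F$ or to $\Theta F\Theta$. The cost is at most $(Ch^{-5}\sigma^{-1})^2I_\sigma(V)$. ∎

### 4.2 The adapted generating function

Fix $\beta\in[\beta_0/2,2\beta_0]$. Define $\gamma$, $P$ and $\mathcal F$ by
$$1+\gamma t_*=\beta\Big((\mu-1)t_*+\frac1\Gamma\Big),\qquad P=\begin{pmatrix}-\mu&\gamma\\0&\mu-1\end{pmatrix},\qquad\mathcal F(H)=S(a)\,\mathcal G(H)\,S(-\beta).$$
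Then $1+\gamma t>0$ on $[0,t_*]$. So $y=t/(1+\gamma t)$ maps $[0,t_*]$ increasingly onto an interval $[0,y_*]$, and $1-\gamma y=(1+\gamma t)^{-1}>0$. Direct computation gives
$$\begin{aligned}X(zE_2)&=S(-\mu z),&\mathcal F(zE_2)&=S(a-\beta+z),\\ X(yE_1)&=\begin{pmatrix}1-\gamma y&0\\-(\mu-1)y&1\end{pmatrix},&\qquad\mathcal F(yE_1)&=F_\beta(t).\end{aligned}\tag{9}$$

Consider the T-shaped set $\mathcal T=\mathcal T_{\rm bar}\cup\mathcal T_{\rm stem}$, where
$$\mathcal T_{\rm bar}=\{zE_2:-2a\le z\le2\beta\},\qquad\mathcal T_{\rm stem}=\{yE_1:0\le y\le y_*\}.$$
The map $\mathcal F$ sends its three ends $2\beta E_2$, $-2aE_2$ and $y_*E_1$ into $K_\delta$. By compactness, on a $c$-neighbourhood of $\mathcal T$ we have $\det X\ge c$, and $\mathcal F$ is smooth with bounds uniform in $\beta$.

Put
$$\rho_0=0,\qquad\rho_j=\frac{1+\gamma t_*}{(\mu-1)t_*+1/(j\Gamma)}\quad(j=1,2),\qquad n_j=(-1,\rho_j),\qquad N_j=n_j\otimes n_j .$$
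Then $N_0=E_1$ and $\beta=\rho_1<\rho_2<2\beta$. In particular, $n_1$ and $n_2$ are linearly independent, uniformly in $\beta$.

**Lemma 7.** There is $c_0=c_0(\delta)>0$ such that
$$d\big(\mathcal F(H+\epsilon N)\big)\ge c_0\epsilon\qquad(0<\epsilon\le c_0)$$
in each of the following cases:

(a) $H\in\mathcal T$ and $N\in\{N_1,N_2,N_1+N_2\}$;

(b) $H\in\mathcal T_{\rm bar}$ and $N\in N_0+\{0,N_1,N_2,N_1+N_2\}$.

*Proof.* Let $\tilde d_i=d_i\circ\mathcal F$. Both functions are nonnegative on $\mathcal T$. There, $\tilde d_1$ vanishes exactly on the bar and at $y_*E_1$, and $\tilde d_2$ vanishes exactly at the three ends. We claim that $D\tilde d_i(H)[N_j]>0$ at each zero $H$ of $\tilde d_i$, for $j=0,1,2$ on the bar and for $j=1,2$ at $y_*E_1$.

By Lemma 3(i) and (5), $D\mathcal F(H)[N_j]$ is a positive multiple of $\mathcal F(H)\,\tau\otimes\tau^\perp$, where
$$\tau=S(\beta)X(H)(\rho_je_1+e_2).$$
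Suppose $\tau$ is a nonzero multiple of $(r,1)$. Then, up to a positive factor,
$$D\tilde d_1[N_j]=c_{11}r+c_{12},\qquad D\tilde d_2[N_j]=-r(c_{12}r+c_{22}).$$
On the well $c_{12}=\delta$, both expressions are positive if $-\delta<r<0$. On the well $c_{12}=-\delta$, both are positive if $r>\Gamma$.

On the bar, (9) gives $r=\beta+\rho_j-\mu z$. We now use (6).

* At $z=2\beta$ we have $c_{12}=\delta$ and $-\delta<r<0$.
* At $z=-2a$ we have $c_{12}=-\delta$ and $r>\Gamma$.
* In between, $c_{11}r+c_{12}=r+a-\beta+z$ is affine in $z$ and positive at both ends. So it is positive throughout.

At $H=y_*E_1$ we have $c_{12}=-\delta$, and
$$(1+\gamma t_*)\,X(H)(\rho_je_1+e_2)=\big(\rho_j,\ 1+\gamma t_*-(\mu-1)t_*\rho_j\big)=\rho_j\Big(1,\frac1{j\Gamma}\Big)\qquad(j=1,2).$$
Hence $r=\beta+j\Gamma>\Gamma$. This proves the claim.

By linearity in $N$ and compactness of the set of pairs $(\beta,H)$, we get $\max\{\tilde d_i(H),\,D\tilde d_i(H)[N]\}\ge c$ in cases (a) and (b). Since $\tilde d_i(H)\ge0$, Taylor's formula finishes the proof. ∎

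### 4.3 The exact replacement

**Proposition 8.** There is $C_0=C_0(\delta)\ge2$ with the following property. Let $\eta,w,\omega\in(0,1]$ and $d(M)\ge\eta$. Every bounded open $V$ carries a pattern with datum $M$ whose cells form two families, with unions $A$ and $B$, such that
$$\nabla u\in K_\delta\ \text{ on }A,\qquad d(\nabla u)\ge\eta/C_0\ \text{ on }B,$$
$$I_\sigma(A)\le\frac{C_0}{\eta^{25}\sigma^4}\,\frac1{w\omega}\,I_\sigma(V),\qquad I_\sigma(B)\le\frac{C_0}{\eta^{25}\sigma^4}\Big(w^\sigma+\frac{\omega^\sigma}w\Big)I_\sigma(V).$$

*Proof.* By Lemma 6, refinement and the symmetries, it suffices to treat $M=\mathcal F(yE_1)$ with $0<y<y_*$, and to obtain the prefactor $C\eta^{-5}\sigma^{-2}$. The function $\tilde d_1$ is Lipschitz on the stem and vanishes at its ends, so $\min(y,y_*-y)\ge c\eta$.

Let $\epsilon=c_*\eta$, where $c_*=c_*(\delta)$ is sufficiently small. The constants in Steps 1–3 do not depend on $c_*$. We use the lengths
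$$w,\qquad\ell=\epsilon^2w,\qquad w'=\epsilon\omega\ell,\qquad\ell'=\epsilon^2w' .$$

**Step 1: the generating function.** Choose an $\ell$-periodic function $g_1\in C^{1,1}(\mathbb R)$ such that, in each period, $y+g_1''$ takes the values
$$0,\quad\epsilon,\quad y_*,\quad\epsilon$$
on four consecutive intervals. The second and fourth intervals have length $w'$. The third has length $(y\ell-2\epsilon w')/y_*$, which makes the mean of $g_1''$ zero. All four lengths are positive, because $w'\le\epsilon\ell$ and $2\epsilon<\min(y,1-y/y_*)$.

Letting $q_1$ range over these intervals gives vertical strips in the $q$-plane. We call them *$0$-strips*, *thin strips* and *$y_*$-strips*.

Choose an $\ell'$-periodic $g_2\in C^{1,1}(\mathbb R)$ with $g_2''\in\{-2a,2\beta\}$ and two jumps of $g_2''$ per period. Normalize $g_1(0)=g_2(0)=0$. Then
$$|g_1^{(k)}|\le C\ell^{2-k},\qquad|g_2^{(k)}|\le C(\ell')^{2-k}\qquad(k=0,1,2).$$

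Let $\Pi_r=\{q:|n_1\cdot q|<r,\ |n_2\cdot q|<r\}$. Choose smooth cut-off functions with values in $[0,1]$ as follows.

| Function | Equals $1$ | Equals $0$ | Bound on derivatives of order $k\le3$ |
|---|---|---|---|
| $\zeta(q_1)$ | on the $0$-strips | on the $y_*$-strips | $C(w')^{-k}$ |
| $\theta_1$ | on $\Pi_1$ | off $\Pi_{1+w'}$ | $C(w')^{-k}$ |
| $\theta_2$ | on $\Pi_{1+w}$ | off $\Pi_{1+2w}$ | $Cw^{-k}$ |
| $\theta_3$ | on $\Pi_{1+2w}$ | off $\Pi_{1+3w}$ | $Cw^{-k}$ |

Define
$$\psi(q)=\frac y2q_1^2+\theta_2\,g_1(q_1)+\theta_1\,\zeta\,g_2(q_2)+\frac\epsilon2\,\theta_3\sum_{j=1}^2\big(|n_j\cdot q|-1\big)_+^2 .\tag{10}$$
This function is $C^{1,1}$ and equals $\frac y2q_1^2$ outside $\Pi_{1+3w}$.

**Step 2: the Hessian.** Let $Z_0$ be $\Pi_1$ with the closed thin strips removed. On $Z_0$, the Hessian equals $g_2''E_2$ in the $0$-strips and $y_*E_1$ in the $y_*$-strips. Therefore
$$\mathcal F(D^2\psi)\in K_\delta\quad\text{a.e. on }Z_0.\tag{11}$$

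Since $\ell/w=\ell'/w'=\epsilon^2$, on $\Pi_{1+2w}$ we have
$$D^2\psi=H(q)+\epsilon N(q)+O(\epsilon^2),$$
where
$$H(q)=(y+\theta_2g_1'')E_1+\theta_1\zeta g_2''E_2,\qquad N(q)=\sum_{j=1}^2\mathbf 1_{\{|n_j\cdot q|>1\}}N_j .$$
Outside $\overline{\Pi}_1$ we have $N(q)\in\{N_1,N_2,N_1+N_2\}$. Almost every point of $\Pi_{1+2w}\setminus Z_0$ falls under one of three cases.

* The point lies in $\Pi_{1+w}$ and in a thin strip. Then $H(q)\in\mathcal T_{\rm bar}+\epsilon N_0$, and Lemma 7(b) applies.
* The point lies in $\Pi_{1+w}\setminus\overline\Pi_1$ and not in a thin strip. Then $H(q)\in\mathcal T_{\rm bar}\cup\{y_*E_1\}$, and Lemma 7(a) applies.
* The point lies outside $\Pi_{1+w}$. Then $\theta_1=0$, so $H(q)\in\mathcal T_{\rm stem}$, and Lemma 7(a) applies.

In each case $d(\mathcal F(D^2\psi))\ge c_0\epsilon-C\epsilon^2$.

On $\Pi_{1+3w}\setminus\Pi_{1+2w}$ only the first and last terms of (10) remain. There the sum over $j$ is $O(w^2)$ and its gradient is $O(w)$. Hence $D^2\psi=yE_1+O(\epsilon)$, and $d(\mathcal F(D^2\psi))\ge\eta-C\epsilon$. For small $c_*$ we conclude that
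$$d\big(\mathcal F(D^2\psi)\big)\ge c_0\epsilon/2\quad\text{a.e. on }\Pi_{1+3w}\setminus Z_0.\tag{12}$$
Moreover, $D^2\psi$ is within $C\epsilon$ of $\mathcal T$ almost everywhere.

**Step 3: the cells.** Put $Z_1=\Pi_{1+3w}\setminus\overline\Pi_{1+w'}$ and $Z_2=\Pi_{1+w'}\setminus\overline Z_0$. The set $Z_1$ is a frame of width $O(w)$. The set $Z_2$ is covered by $O(1/\ell)$ strips of width $O(w')$ and bounded length. Counting squares of a regular grid, we find:

* $Z_0$ meets at most $C(\ell')^{-2}$ squares of side $\ell'$;
* $Z_1$ meets at most $Cw\ell^{-2}$ squares of side $\ell$;
* $Z_2$ meets at most $Cw'\ell^{-1}(\ell')^{-2}$ squares of side $\ell'$.

Cut these squares along the lines $|n_j\cdot q|\in\{1,1+w',1+3w\}$, $j=1,2$, and along the jump lines of $g_1''$. For $Z_0$ and $Z_2$, cut also along the jump lines of $g_2''$. The term containing $g_2$ vanishes on $Z_1$. Each square is cut by a bounded number of lines. Up to a null set, this splits each $Z_i$ into open convex pieces on which $\psi$ is smooth.

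On the pieces of $Z_0$, $\psi$ is quadratic. Differentiating (10) gives $|D^3\psi|\le C/w$ on the pieces of $Z_1$, and $|D^3\psi|\le C/w'$ on the pieces of $Z_2$. So $D^2\psi$ oscillates by at most $C\epsilon^2$ on each piece.

Apply Lemma 4 on every piece of $Z_1$ and $Z_2$. This changes the Hessian by $O(\epsilon^2)$. It preserves (11), and it preserves (12) with $c_0\epsilon/4$ on the right. The modified function is locally quadratic on open subsets $Z_i'\subset Z_i$ of full measure. By (I2) and the counts above,
$$\begin{aligned}I_\sigma(Z_0')&\le C\sigma^{-1}(\ell')^{\sigma-1}\le C\sigma^{-1}\epsilon^{-5}(w\omega)^{-1},\\ I_\sigma(Z_1')&\le C\sigma^{-2}\,w\,\ell^{\sigma-1}\le C\sigma^{-2}\epsilon^{-2}\,w^\sigma,\\ I_\sigma(Z_2')&\le C\sigma^{-2}\,w'\ell^{-1}(\ell')^{\sigma-1}\le C\sigma^{-2}\epsilon^{-4}\,\omega^\sigma/w .\end{aligned}$$

**Step 4: the deformation.** Apply Lemma 3(ii) to the modified function to obtain $\Phi$ and $v$. Set $u(x)=S(a)\,v(S(-\beta)x)$. This is a pattern with datum $M$ on the parallelogram $S(\beta)X(yE_1)\Pi_{1+3w}$. Its gradients are the images under $\mathcal F$ of the Hessians. Take
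$$A=S(\beta)\Phi(Z_0'),\qquad B=S(\beta)\Phi(Z_1'\cup Z_2').$$
The bi-Lipschitz constants of $\Phi$ and of the parallelogram are bounded in terms of $\delta$. Now (I1) and (4) give the claim. ∎

### 4.4 Iteration

**Proposition 9.** For $0<\eta\le1$ there is $C=C(\delta,\eta)$ with the following property. If $d(M)\ge\eta$, then every bounded open $V$ carries a pattern $(u,O)$ with datum $M$, with all gradients in $K_\delta$, and with
$$I_\sigma(O)\le\exp(C\sigma^{-5})\,I_\sigma(V)\qquad\text{for all }\sigma\in(0,1).\tag{13}$$

*Proof.* In this proof constants may depend on $\eta$. By (4) we may take $V=(0,1)^2$. Start with the map $Mx$ and $B_0=V$. At step $k\ge1$, refine every cell of $B_{k-1}$ by Proposition 8, with parameters
$$\eta_k=C_0^{1-k}\eta,\qquad w_k=e^{-k^{3/2}},\qquad\omega_k=e^{-k^2}.$$
This produces a map $u_k$ and disjoint open sets $A_k,B_k\subset B_{k-1}$. The prefactor in Proposition 8 is at most $\sigma^{-4}e^{C_1k}$. Hence
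$$I_\sigma(A_k)\le m_k:=\sigma^{-4}e^{C_1k+2k^2}I_\sigma(B_{k-1}),$$
$$m_{k+1}\le\lambda_km_k,\qquad\lambda_k:=\sigma^{-4}e^{C_2k}\big(e^{-\sigma k^{3/2}}+e^{k^{3/2}-\sigma k^2}\big).$$

Suppose $k\ge C_3^2\sigma^{-2}$, where $C_3\ge2$. Then $\sigma^{-4}\le k^2$, and the bracket is at most $2e^{-\sigma k^{3/2}}\le2e^{-C_3k}$. So $\lambda_k\le\frac12$ if $C_3$ is large. For each of the $O(\sigma^{-2})$ smaller values of $k$ we have $\lambda_k\le\exp(C\sigma^{-3})$. Since $m_1\le C\sigma^{-5}$, we obtain
$$\sum_km_k\le\exp(C\sigma^{-5}).$$

In particular $|B_k|\le I_\sigma(B_k)\le m_{k+1}\to0$. The maps $u_k$ are uniformly Lipschitz, because their gradients lie in $\{d\ge0\}$. Also $u_j=u_k$ outside $B_k$ for $j\ge k$. So they converge uniformly to a Lipschitz map $u$, which equals $u_k$ on $A_k$. The open set $O=\bigcup_kA_k$ has full measure in $V$, and $I_\sigma(O)\le\sum m_k$. ∎

## 5. General wells

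Let $K$ be as in Theorem 1. Call a set $\mathcal A\subset SL_2$ *good* if there is a constant $C$ such that, for each $M\in\mathcal A$, every bounded open $V$ carries a pattern with datum $M$, with gradients in $K$, satisfying (13).

**Proposition 10.** Every compact subset of $\operatorname{int}K^{qc}$ is good.

*Proof.* Let $\mathcal W\subset SL_2$ be the set of matrices having a good neighbourhood. It is open and invariant under left rotations, and its compact subsets are good. We must show that each $M\in\operatorname{int}K^{qc}$ belongs to $\mathcal W$.

For a unit vector $e$, the function $F\mapsto|Fe|^2$ is convex. It has no local maximum on $SL_2$, since it is strictly convex along the lines $F(\mathrm{Id}+te^\perp\otimes e)$. Hence
$$|Me|<\max_{A\in K}|Ae|\qquad\text{for all unit vectors }e.\tag{14}$$
For $K=K_\delta$ this gives $M\in U$, and Proposition 9 finishes the proof. For general $K$ we need two observations.

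*The set $\mathcal W$ is lamination convex.* Suppose $F$ lies strictly between rank-one connected matrices $F_\pm\in\mathcal W$. Then $\det F=1$, and $F^{-1}(F_+-F_-)$ is traceless of rank one. After relabelling, $F_\pm=F(\mathrm{Id}+t_\pm\tau\otimes\tau^\perp)$ with $t_-<0<t_+$. Fix a small $h$. For all data near $F$, Lemma 5 gives patterns with gradients in fixed good neighbourhoods of $F_\pm$. Refining their cells shows that $F\in\mathcal W$.

*We have $K\subset\overline{\mathcal W}$.* By (14) and $\det M=1$, the set $K$ contains at least two wells. Let $SO(2)A\ne SO(2)B$ be any two of them. The singular values of $BA^{-1}$ lie on either side of $1$, so $BA^{-1}$ preserves the length of some unit vector. Hence $R_2BA^{-1}R_1=S(2b)$ for some rotations $R_1,R_2$ and some $b\ne0$.

Right multiplication by $T=A^{-1}R_1S(-b)$ maps the two wells onto $K_\delta$ with $\delta=|b|$. Proposition 9 and a linear change of variables give $UT^{-1}\subset\mathcal W$. Finally, $K_\delta\subset\overline U$ by (7) and the symmetries. So both wells lie in $\overline{\mathcal W}$.

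By (14), the second observation and compactness of the unit circle, there are $A_1,\dots,A_n\in\mathcal W$ with $|Me|\le\max_i|A_ie|$ for all $e$. Bhattacharya and Dolzmann [BD] proved that for $A_i\in SL_2$ the lamination convex hull of $\bigcup_iSO(2)A_i$ is
$$\{F\in SL_2:\ |Fe|\le\max_i|A_ie|\text{ for all }e\}.$$
The first observation now gives $M\in\mathcal W$. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

Summing (2) over dyadic layers gives $I_\sigma(\Omega)\le C/\sigma$. Let $\mathcal A\subset\operatorname{int}K^{qc}$ be a compact neighbourhood of $\nabla u_0(\overline\Omega)$ in $SL_2$.

**Piecewise affine approximation of $u_0$.** Fix a small $\kappa>0$. Divide each Whitney square of $\Omega$ into $n^2$ congruent open squares $Q$. Then $\sum_QI_\sigma(Q)\le Cn\sigma^{-2}$. Let $M_Q$ be the value of $\nabla u_0$ at the centre of $Q$. For large $n$, the map $f=M_Q^{-1}u_0$ satisfies $|\nabla f-\mathrm{Id}|\le\kappa$ on each $Q$.

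Extend $f-\mathrm{id}$ from $Q$ to a $\kappa$-Lipschitz map $z$ of the plane. Put $\Psi=\mathrm{id}+z/2$ and $v=z\circ\Psi^{-1}$. Then
$$\Psi^{-1}=\mathrm{id}-v/2,\qquad f\circ\Psi^{-1}=\mathrm{id}+v/2\ \text{ on }\Psi(Q).$$
So $\det\nabla f=1$ means that $\operatorname{div}v=0$ on the simply connected set $\Psi(Q)$. There $v=J\nabla\psi$ with $|D^2\psi|\le C\kappa$. Take $\varphi$ from Lemma 4, and set
$$\tilde v=v+J\nabla\varphi,\qquad\tilde f=(\mathrm{id}+\tilde v/2)\circ(\mathrm{id}-\tilde v/2)^{-1}.$$

The field $\tilde v$ is $C\kappa$-Lipschitz and equals $v$ outside $\Psi(Q)$. Hence $\mathrm{id}-\tilde v/2$ is $2$-bi-Lipschitz and maps $\Psi(Q)$ onto $Q$. We have $\tilde f=f$ on $\partial Q$. In $Q$ we have $\det\nabla\tilde f=1$ and $|\nabla\tilde f-\mathrm{Id}|\le C\kappa$. Moreover, $\tilde f$ is locally affine on an open subset of $Q$ of full measure and of cost at most $C\sigma^{-1}I_\sigma(Q)$.

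Replace $u_0$ by $M_Q\tilde f$ on every $Q$. For small $\kappa$, all the new gradients lie in $\mathcal A$.

**The solution.** Refine every cell by Proposition 10. We obtain a Lipschitz map $u$ that is locally affine, with $\nabla u\in K$, on an open set $O\subset\Omega$ of full measure. Moreover,
$$I_\sigma(O)\le\exp(C\sigma^{-5})\qquad\text{for all }\sigma\in(0,1).\tag{15}$$
Put $\Sigma=\overline\Omega\setminus O$. The difference $u-u_0$ vanishes on $\partial\Omega$ and on every $\partial Q$, and its Lipschitz constant is bounded independently of $n$. So $|u-u_0|\le\varrho$ if $n$ is large. This proves statements 1 and 2.

For $x\in O$ we have $\operatorname{dist}(x,\Sigma)=\operatorname{dist}(x,\mathbb R^2\setminus O)$. By (2), (15) and Chebyshev's inequality,
$$|\{\operatorname{dist}(\cdot,\Sigma)<r\}|\le C_\Omega r+r^{1-\sigma}\exp(C\sigma^{-5}).$$
The choice $\sigma=(\log\frac1r)^{-1/6}$ gives (3).

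Finally, let $g$ be $\nabla u$ or a bounded function of it. For $x\in O$, $g$ is constant on the ball of radius $\operatorname{dist}(x,\Sigma)$ about $x$. So for $0<sp<1$,
$$\int_\Omega\int_\Omega\frac{|g(x)-g(x')|^p}{|x-x'|^{2+sp}}\,dx'\,dx\le(2\|g\|_\infty)^p\,\frac{2\pi}{sp}\,I_{1-sp}(O)<\infty .$$
This proves statement 4. ∎

### Proof of Theorem 2

(a) Suppose $\nabla u\in W^{s,p}(\Omega)$ with $sp\ge1$. Distinct wells are a positive distance apart, so each phase indicator $\chi$ is a Lipschitz function of $\nabla u$. Hence $\chi\in W^{s,p}(\Omega)$. Since $\chi$ takes only the values $0$ and $1$, and $\Omega$ is bounded,
$$\int_\Omega\int_\Omega\frac{|\chi(x)-\chi(x')|}{|x-x'|^3}\,dx'\,dx<\infty .$$
A function with this property on a connected planar open set is constant [Br]. So $\nabla u$ takes values in a single well. By Liouville's rigidity theorem, $u$ is affine. Then $M\in K$, a contradiction.

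(b) For admissible $v$, the mean of $\nabla v$ is $M$. The Poincaré inequality in $BV$ gives
$$|\Omega|\operatorname{dist}(M,K)\le|\Omega|^{1/2}\,\|\operatorname{dist}(\nabla v,K)\|_{L^2}+C|D^2v|(\Omega).$$
This implies $E(\varepsilon)\ge c\varepsilon$.

For the upper bound, take $u$ and $\Sigma$ from Theorem 1 with $u_0=Mx$. Extend $z=u-Mx$ by zero. Let $\phi_\varepsilon$ be a standard radial mollifier supported in $B_\varepsilon$. Let $\vartheta$ be a smooth cut-off with $|D^k\vartheta|\le C\varepsilon^{-k}$ for $k\le2$, equal to $0$ where $\operatorname{dist}(x,\mathbb R^2\setminus\Omega)\le\varepsilon$ and to $1$ where this distance is at least $2\varepsilon$. Put
$$v=Mx+\vartheta\,(z*\phi_\varepsilon).$$
Where $\vartheta\ne1$ we have $|z*\phi_\varepsilon|\le C\varepsilon$. Hence $|\nabla v|\le C$ and $|D^2v|\le C/\varepsilon$ everywhere. At points of $\Omega$ at distance greater than $2\varepsilon$ from $\Sigma$, the map $v$ equals $u$ and is locally affine with gradient in $K$. Therefore
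$$E(\varepsilon)\le C\,|\{\operatorname{dist}(\cdot,\Sigma)\le2\varepsilon\}|,$$
and (3) gives the upper bound after enlarging $C$. ∎
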